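\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{The Michael-Simon inequality for asymmetric surface tensions}
\author{Claude}
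\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which convex surface tensions satisfy a Michael-Simon inequality on closed oriented hypersurfaces, with no assumption of symmetry or smoothness. The inequality holds if and only if the Wulff shape has no affine retraction onto a tetrahedron. In $\bR^3$, tetrahedral crystals are therefore the only exception. As consequences, we obtain Allard's regularity and compactness theorems for every smooth elliptic surface tension, even or not. For these energies we also show that the critical points of the isoperimetric problem among sets of finite perimeter are finite unions of equal Wulff shapes.
\end{abstract}

\maketitle

\section{Introduction}

We classify the convex energies of oriented hypersurfaces that satisfy a Michael-Simon inequality~\cite{MS}. Throughout, $m\geq2$ and $N=m+1$. A \textbf{surface tension} is a convex, positively one-homogeneous function $F$ on $\bR^N$ that is positive away from the origin. It is the support function of its \textbf{Wulff shape} $W$, and it assigns the energy $\int F(\nu)\,d\cH^m$ to a hypersurface with unit normal $\nu$.

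Anisotropic energies have no monotonicity formula of the classical type~\cite{All74}. For this reason, Allard's theory of critical points~\cite{All72} was long available for them only under an assumed lower density bound~\cite{All86}. A Michael-Simon inequality supplies that bound. De Philippis and Pigati~\cite{DP} proved one for surfaces in $\bR^3$ and integrands near the area. Firester and Tsiamis~\cite{FT}, using the work of Gennaioli and Rindler~\cite{GR}, proved it for all \emph{even} convex $C^1$ hypersurface integrands and their small perturbations. De Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR} then treated every integrand on the unoriented Grassmannian that satisfies the rank part of the atomic condition of~\cite{DDG}. De Rosa, Firester, and Tsiamis~\cite{DFT} obtained a regularity theorem in higher codimension.

In codimension one, these results require the Wulff shape to be centrally symmetric, or nearly so. Symmetry enters through the bound $|\nabla F(\nu)\cdot y|\leq F(y)$, which is equivalent to it. By contrast, neither the Wulff theorem nor the regularity theory of minimizing boundaries~\cite{SSA} needs symmetry, and many crystals lack it. We show that without symmetry the inequality can fail, and that it fails for exactly one reason.

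We say that $W$ has a \textbf{tetrahedral retract} if there are points $x_1,\dots,x_4\in W$ and affine functions $\lambda_1,\dots,\lambda_4$ on $\bR^N$ with
\begin{equation}\label{eqn:retract}
\lambda_i\geq0\ \text{ on } W,\qquad \lambda_1+\dots+\lambda_4=1,\qquad \lambda_i(x_j)=\delta_{ij}.
\end{equation}
The map $x\mapsto\sum_i\lambda_i(x)x_i$ then retracts $W$ onto a tetrahedron. Oriented varifolds $V$, their first variation $\delta_FV$, and their boundary $\partial V$ are recalled in Section~\ref{section:prelim}. We call $V$ closed if $\partial V=0$.

\begin{theorem}\label{thm:main}
For a surface tension $F$ on $\bR^{m+1}$, the following are equivalent.
\begin{enumerate}[(i)]
\item The Wulff shape of $F$ has no tetrahedral retract.
\item There is a constant $C$ such that every rectifiable oriented $m$-varifold $V$ of finite mass, carried by a set $M$ with $\cH^m(M)<\infty$, satisfies
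\begin{equation}\label{eqn:MS}
\|V\|(\bR^N)\leq C\,\cH^m(M)^{\frac1m}\bigl(|\delta_FV|(\bR^N)+|\partial V|(\bR^N)\bigr).
\end{equation}
\item There is a constant $C$ such that $\|V\|(\bR^N)^{\frac{m-1}{m}}\leq C|\delta_FV|(\bR^N)$ for every compact polyhedral $m$-cycle $V$ of multiplicity one.
\end{enumerate}
In $\bR^3$, these properties hold unless the Wulff shape is a tetrahedron.
\end{theorem}

Condition $(i)$ holds whenever $F$ is $C^1$ away from the origin, however asymmetric it is. It also holds for every $F$, possibly crystalline, with $F(-\nu)<3F(\nu)$ on $\bS^m$, and the number $3$ is optimal; see Remark~\ref{rmk:examples}. For a tetrahedron, we construct a complete stationary polyhedral surface inside a cylinder of bounded radius.

\begin{corollary}\label{cor:density}
Suppose that $W$ has no tetrahedral retract. There is a constant $c(F)>0$ such that every closed integral varifold $V$ in $B_r(x)$ with $x\in\spt\|V\|$ and mean curvature bounded by $r^{-1}$ satisfies $\|V\|(B_r(x))\geq cr^m$.
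\end{corollary}

We call $F$ \textbf{elliptic} if it is smooth away from the origin and $D^2F(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\neq0$. Our second result is Allard's regularity theorem for this entire class.

\begin{theorem}\label{thm:allard}
For every elliptic $F$ there is an $\ve>0$ with the following property. Let $V$ be a closed integral varifold in $B_r(x_0)$ with mean curvature bounded by $\Lambda$ and with $x_0\in\spt\|V\|$. Suppose that, for some affine hyperplane $P$,
\[
\|V\|(B_r(x_0))\leq\tfrac32\omega_mr^m,\qquad r^{-m-2}\int_{B_r(x_0)}\dist(x,P)^2\,d\|V\|+\Lambda r\leq\ve.
\]
Then, in $B_{r/2}(x_0)$, $V$ is an oriented graph over a subset of $P$, with multiplicity one and of class $C^{1,\alpha}$ for all $\alpha<1$.
\end{theorem}

\begin{corollary}\label{cor:compactness}
Let $F$ be elliptic.
\begin{enumerate}[(i)]
\item If the boundary of a set $E$ of locally finite perimeter has bounded mean curvature, then $\partial^*E$ is a $C^{1,\alpha}$ hypersurface, relatively open in its closure, and $\cH^m(\overline{\partial^*E}\setminus\partial^*E)=0$.
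\item A sequence of closed integral varifolds with locally bounded masses and mean curvature bounded by $\Lambda$ subconverges to a closed integral varifold with mean curvature bounded by $\Lambda$.
\end{enumerate}
\end{corollary}

As an application, we identify all critical points of the isoperimetric problem.

\begin{theorem}\label{thm:alexandrov}
Let $F$ be elliptic, and let $E$ be a set of finite perimeter with $0<|E|<\infty$. Suppose that $E$ is critical for $\int_{\partial^*E}F(\nu)\,d\cH^m$ under volume-preserving variations. Then, up to a null set, $E$ is a finite union of translates of $RW$ with disjoint interiors, for some $R>0$.
\end{theorem}

For smooth sets, this is due to He, Li, Ma, and Ge~\cite{HLMG}. For sets of finite perimeter and the area functional, it is due to Delgadino and Maggi~\cite{DM}. De Rosa, Kolasi\'nski, and Santilli~\cite{DKS} proved it for elliptic norms assuming $\cH^m(\overline{\partial^*E}\setminus\partial^*E)=0$, a hypothesis which for norms now follows from~\cite{FT}.

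\subsection{Strategy of the proof}
The analytic input is the estimate of~\cite{DGPR} for matrix-valued measures with controlled divergence. It requires that all averages of the matrices involved have rank at least $m$. A closed oriented hypersurface obeys a second conservation law besides the balance of stress: its normal measure is curl-free. We apply the estimate to the two laws together.

An average of too low a rank then has zero mean normal. From such an average we build a family of probability measures on $W$, depending affinely on a point of $W$, whose barycenter map acts as a point reflection on a planar projection of $W$. Four extreme points of that projection yield the retract. Conversely, a retract yields a stationary chain of tetrahedra with alternating orientations.

For regularity we follow the scheme of~\cite{All86}; see also~\cite{DFT}. On a closed varifold, translating $W$ does not change the first variation. For each direction $e$ we move the origin to the midpoint of the two points of $\partial W$ with normals $\pm e$. After this translation, the inequality behind the Caccioppoli estimate holds in the direction $e$, although no single translation serves all directions.

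\section{Preliminaries}\label{section:prelim}

\subsection{Oriented varifolds}
Following Hutchinson~\cite{Hut}, an \textbf{oriented varifold} in an open set $U\subset\bR^N$ is a Radon measure $V$ on $U\times\bS^m$, with weight $\|V\|$. All varifolds below are oriented. We call $V$ \textbf{rectifiable} if
\[
V=\cH^m\mres M\otimes(\theta_+\delta_{\nu(x)}+\theta_-\delta_{-\nu(x)})
\]
for a Borel rectifiable set $M$ with unit normal $\nu$, where $\theta_\pm\geq0$ and $\theta_++\theta_->0$ on $M$. It is \textbf{integral} if $\theta_\pm$ are integers. The \textbf{boundary} of $V$ acts on skew-symmetric matrix fields $S\in C^1_c(U)$ by
\[
\partial V(S):=\int\nu\cdot\Div S\,dV,
\]
where $\Div$ is taken row by row. Up to Hodge duality, this is the boundary of the current induced by $V$. The reduced boundary of a set, oriented by its outer normal, is a closed integral varifold.

The subdifferential of $F$ is $\partial F(\nu)=\{\xi\in W:\xi\cdot\nu=F(\nu)\}$. On the compact set $\cN:=\{(\nu,\xi):\nu\in\bS^m,\ \xi\in\partial F(\nu)\}$ we define the \textbf{stress}
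\[
B(\nu,\xi):=F(\nu)I-\nu\otimes\xi,\qquad\text{so that }\ B(\nu,\xi)\nu=0.
\]
The map $x\mapsto x+tX(x)$ changes the area vector $\nu$ by $t(\dv X\,\nu-DX^t\nu)+O(t^2)$. The right derivative of the energy at $t=0$ is therefore
\[
\delta_FV(X)=\int\max_{\xi\in\partial F(\nu)}B(\nu,\xi):DX\,dV,\qquad X\in C^1_c(U;\bR^N).
\]
We set $|\delta_FV|(U):=\sup\{-\delta_FV(X):|X|\leq1\}$. For $F\in C^1$, this is the usual total first variation.

A \textbf{Cahn-Hoffman field} is a measurable selection $\xi(x,\nu)\in\partial F(\nu)$. These fields form a convex, weak-$*$ compact subset of $L^\infty(V)$, and $B$ is affine in $\xi$. The minimax theorem thus gives
\begin{equation}\label{eqn:minimax}
|\delta_FV|(U)=\min_{\xi}\sup_{|X|\leq1}\int B(\nu,\xi):DX\,dV.
\end{equation}
We say that $V$ has \textbf{mean curvature bounded by $\Lambda$} if $|\int B(\nu,\xi):DX\,dV|\leq\Lambda\int|X|\,d\|V\|$ for some Cahn-Hoffman field and all $X$. Constants $c,C$ depend only on $F$ unless stated otherwise.

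\subsection{Measures with controlled divergence}
We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{DGPR}}]\label{thm:DGPR}
Let $D\geq N$, and let $\cK\subset\bR^{D\times N}$ be a compact convex set of matrices of rank at least $m$. Let $\mu=\theta\cH^m\mres M$ be a finite positive measure, where $M$ is Borel and $\cH^m(M)<\infty$. If $A:M\to\cK$ is measurable and $\Div(A\mu)$ is a finite measure, then
\[
\mu(\bR^N)\leq C\,\cH^m(M)^{\frac1m}|\Div(A\mu)|(\bR^N).
\]
The constant depends only on $N$, the minimum over $\cK$ of the $m$-th singular value, and the maximum over $\cK$ of the first.
\end{theorem}

For $(\nu,\xi)\in\cN$, we define the \textbf{augmented stress} as the linear map
\[
\widehat B(\nu,\xi):\bR^N\to\bR^N\oplus\textstyle\bigwedge^2\bR^N,\qquad \widehat B(\nu,\xi)\zeta:=\bigl(B(\nu,\xi)\zeta,\ \nu\wedge\zeta\bigr).
\]
We let $\cK_F$ be the convex hull of the matrices $F(\nu)^{-1}\widehat B(\nu,\xi)$; it is compact. Given $V$ and a Cahn-Hoffman field, the projection of $\widehat B\,V$ to $U$ has the form $A\mu$, where $\mu$ is the projection of $F(\nu)V$ and $A$ takes values in $\cK_F$. The first $N$ rows of $\Div(A\mu)$ form the distribution $X\mapsto-\int B:DX\,dV$. The remaining rows are, up to sign, the components of $\partial V$.

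\section{Proof of the main theorem}

\subsection{From a loss of rank to a retract}

\begin{proposition}\label{prop:rank}
If $\cK_F$ contains a matrix of rank less than $m$, then $W$ has a tetrahedral retract.
\end{proposition}

\begin{proof}
Write the matrix as $\int\widehat B\,d\sigma$, where $\sigma$ is a finitely supported positive measure on $\cN$ with $\int F(\nu)\,d\sigma=1$. Its kernel contains a two-dimensional space $Z$. The vector $\int\nu\,d\sigma$ is parallel to every nonzero element of $Z$, so it vanishes. Hence
\begin{equation}\label{eqn:kernel}
\int\nu\,d\sigma=0,\qquad\int(\xi\cdot\zeta)\,\nu\,d\sigma=\zeta\quad\text{for }\zeta\in Z.
\end{equation}
For $x\in\bR^N$, consider the measure
\[
\sigma_x:=(F(\nu)-\nu\cdot x)\,\sigma.
\]
It depends affinely on $x$, has total mass one by~\eqref{eqn:kernel}, and is non-negative when $x\in W$.

Let $\bar\xi:=\int F(\nu)\,\xi\,d\sigma$, and let $\Pi(x)$ be the orthogonal projection of $x-\frac12\bar\xi$ onto $Z$. By~\eqref{eqn:kernel}, we have $\int\xi\cdot\zeta\,d\sigma_x=(\bar\xi-x)\cdot\zeta$ for $\zeta\in Z$. Equivalently,
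\begin{equation}\label{eqn:reflection}
\int\Pi(\xi)\,d\sigma_x=-\Pi(x).
\end{equation}
The set $K:=\Pi(W)$ is a convex body in the plane $Z$, and~\eqref{eqn:reflection} shows that $-K\subset K$. Thus $K$ is centrally symmetric, so it has at least four distinct extreme points $q_1,\dots,q_4$.

Choose $x_j\in W$ with $\Pi(x_j)=-q_j$. By~\eqref{eqn:reflection}, the image of $\sigma_{x_j}$ under $(\nu,\xi)\mapsto\Pi(\xi)$ is a probability measure on $K$ whose barycenter is the extreme point $q_j$. It is therefore the Dirac mass at $q_j$. It follows that the affine functions
\[
\lambda_i(x):=\sigma_x(\{\Pi(\xi)=q_i\})\quad\text{for }i=1,2,3,\qquad\lambda_4:=1-\lambda_1-\lambda_2-\lambda_3,
\]
satisfy~\eqref{eqn:retract}.
\end{proof}

\subsection{A stationary chain of tetrahedra}

\begin{proposition}\label{prop:chain}
Suppose that $W$ has a tetrahedral retract. For each integer $L\geq1$, there is a compact polyhedral cycle $V_L$ of multiplicity one with
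\[
\|V_L\|(\bR^N)\geq cL^{m-1},\qquad|\delta_FV_L|(\bR^N)\leq CL^{m-2}.
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} We construct the cycle. Let $n_i:=-\nabla\lambda_i$. For $j\neq i$, the point $x_j$ minimizes $\lambda_i$ on $W$, so
\begin{equation}\label{eqn:vertices}
x_j\in\partial F(n_i)\qquad\text{for }j\neq i.
\end{equation}
By~\eqref{eqn:retract}, the space $Y$ spanned by the vectors $x_i-x_j$ is three-dimensional, and $Y':=\bigcap_in_i^\perp$ is a complement of $Y$. Let $I_L\subset Y'$ be an $(m-2)$-dimensional cube of side $L$, which is a point when $m=2$. Set
\[
\Delta:=\conv\{x_1,\dots,x_4\},\qquad v:=x_1+x_2-x_3-x_4,
\]
\[
\Delta_k^+:=\Delta+kv,\qquad\Delta_k^-:=x_1+x_2-\Delta+kv.
\]
The tetrahedra $\Delta_k^+$ and $\Delta_k^-$ share the edge $[x_1,x_2]+kv$. The tetrahedra $\Delta_{k-1}^-$ and $\Delta_k^+$ share the edge $[x_3,x_4]+kv$. In each case, the two are exchanged by the point reflection in the midpoint of the common edge. There are no other intersections, since $\lambda_1+\lambda_2$ ranges over $[2k,2k+1]$ on $\Delta_k^+$ and over $[2k+1,2k+2]$ on $\Delta_k^-$.

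For $0\leq k<L$, orient the boundary of $\Delta_k^+ +I_L$ by its outer normal and the boundary of $\Delta_k^-+I_L$ by its inner normal. Let $V_L$ be the sum of these cycles. It has multiplicity one and mass at least $cL^{m-1}$.

\smallskip\noindent\textbf{Step 2.} We choose a Cahn-Hoffman field. Each face of the form $(\text{triangle})+I_L$ has normal $n_i/|n_i|$ for some $i$, and we say that it has type $i$. Write $1'=2$, $2'=1$, $3'=4$, $4'=3$. On faces of type $i$ we take $\xi=x_{i'}$, which is allowed by~\eqref{eqn:vertices}. The remaining faces lie over $\partial I_L$, and on each of them we take any admissible constant.

Since $B\nu=0$, a face $f$ with outer conormal $\eta$ contributes
\[
\int_fB:DX\,d\cH^m=\int_{\partial f}X\cdot B\eta\,d\cH^{m-1}.
\]
Fix an $(m-1)$-dimensional ridge. Let $J$ be the orthogonal projection onto its normal plane, followed by a rotation through a right angle in that plane. An adjacent face has $\eta=\pm J\nu$, and
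\[
BJ\nu=(\xi\cdot\nu)J\nu-(\xi\cdot J\nu)\nu=J\xi.
\]
Two faces of the same cell occur with opposite signs. Their contributions therefore cancel if the difference of their Cahn-Hoffman vectors is parallel to the ridge.

\smallskip\noindent\textbf{Step 3.} We check the ridges $(\text{edge})+I_L$. Faces of types $i\in\{1,2\}$ and $j\in\{3,4\}$ meet along an edge parallel to $x_{i'}-x_{j'}$, so their contributions cancel. Every other edge, apart from the two ends of the chain, is shared by two tetrahedra. The four faces at such an edge form two pairs, matched by the point reflection. The faces of each pair lie in one hyperplane, on opposite sides of the ridge, and have the same $\nu$ and $\xi$. Their contributions cancel as well.

Only the two end ridges and the ridges over $\partial I_L$ remain. Their total $\cH^{m-1}$-measure is at most $CL^{m-2}$, and~\eqref{eqn:minimax} gives the claim.
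\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $(i)$. By Proposition~\ref{prop:rank}, Theorem~\ref{thm:DGPR} applies to $\cK_F$. We use it for the augmented stress of $V$, with a Cahn-Hoffman field that attains the minimum in~\eqref{eqn:minimax}. This gives $(ii)$, which clearly implies $(iii)$.

If $(i)$ fails, Proposition~\ref{prop:chain} contradicts $(iii)$ as $L\to\infty$, because $\frac{(m-1)^2}{m}=m-2+\frac1m$.

Finally, in $\bR^3$ the conditions~\eqref{eqn:retract} force $\Delta\subset W\subset\bigcap_i\{\lambda_i\geq0\}=\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $V$ be closed and integral, with mean curvature bounded by $\Lambda$, and let $u\in C^1_c$ be non-negative. Since $\widehat B\nu=0$, the product rule and~\eqref{eqn:MS}, applied to $uV$, give
\begin{equation}\label{eqn:functional}
\int u\,d\|V\|\leq C\,\|V\|(\{u>0\})^{\frac1m}\int\bigl(|\nabla^Mu|+\Lambda u\bigr)\,d\|V\|.
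\end{equation}
With radial cutoffs, we find that $g(s):=\|V\|(B_s(x))>0$ satisfies $g\leq Cg^{1/m}(g'+r^{-1}g)$ for a.e.~$s<r$. If $Cg(r)^{1/m}\geq r/2$, we are done. Otherwise the last term can be absorbed, so $(g^{1/m})'\geq c$ a.e.~on $(0,r)$, and we integrate.
\end{proof}

\begin{remark}\label{rmk:examples}
We comment on the scope of Theorem~\ref{thm:main}.
\begin{enumerate}[$(i)$]
\item A tetrahedral retract places a triangle in $\partial W$, so there is none when $W$ is strictly convex, that is, when $F\in C^1$. Also,~\eqref{eqn:retract} gives $F(n_i)=\lambda_i(0)$ and $F(-n_i)=1-\lambda_i(0)$. Hence $\sum_iF(-n_i)=3\sum_iF(n_i)$, and there is no retract if $F(-\nu)<3F(\nu)$ on $\bS^m$. A tetrahedron centered at its barycenter satisfies $F(-\nu)\leq3F(\nu)$, so the number $3$ cannot be improved. In general probabilistic theories, points as in~\eqref{eqn:retract} are called perfectly distinguishable states~\cite{BH}; see~\cite{MK} for the role of asymmetry there.
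\item The rank condition holds on a convex neighborhood of $\cK_F$, so the constant in~\eqref{eqn:MS} is locally uniform in $F$. For the same reason,~\eqref{eqn:MS} holds for small $C^1$ perturbations, convex or not, of any $C^1$ surface tension.
\item The constant is unbounded among elliptic surface tensions near any $F$ with a tetrahedral retract. To see this, take the convex hull of $W$ and the four points $x_{i'}+t(x_{i'}-x_i)$, with $t>0$. The $i$-th of these points is the unique maximizer of $n_i\cdot x$ on the hull. Smoothing and letting $t\downarrow0$ gives elliptic $F_k\to F$ with $\nabla F_k(n_i)\to x_{i'}$. Then $\limsup_k|\delta_{F_k}V_L|(\bR^N)\leq CL^{m-2}$ for each $L$.
\item The cycle $V_L$ bounds a function with values in $\{-1,0,1\}$. We do not know whether the inequality holds for boundaries of sets when $W$ has a tetrahedral retract.
\end{enumerate}
\end{remark}

\section{Regularity and compactness}

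From now on $F$ is elliptic, so Corollary~\ref{cor:density} and~\eqref{eqn:functional} apply. We write
\[
\bE(x,r,P):=r^{-m-2}\int_{B_r(x)}\dist(\cdot,P)^2\,d\|V\|.
\]
If $V$ is closed and integral and $\bE(x,r,P)+\Lambda r\leq1$, the density bound implies
\begin{equation}\label{eqn:height}
\dist(y,P)\leq Cr\,\bE(x,r,P)^{\frac1{m+2}}\qquad\text{for }y\in\spt\|V\|\cap B_{r/2}(x).
\end{equation}
The same holds on $B_{sr}(x)$ for any $s<1$, with $C$ depending on $s$.

\subsection{Recentering the Wulff shape}
For $e\in\bS^m$, define
\[
p:=\tfrac12\bigl(\nabla F(e)+\nabla F(-e)\bigr),\qquad w:=\tfrac12\bigl(\nabla F(e)-\nabla F(-e)\bigr),\qquad a:=w\cdot e\geq c.
\]
For $\nu\in\bS^m$, set
\[
F_e(\nu):=F(\nu)-p\cdot\nu,\qquad b_e(\nu):=F_e(\nu)w-(\nu\cdot w)\nabla F_e(\nu),\qquad\tau:=\min_\pm|\nu\mp e|.
\]
For even $F$ we have $p=0$, and $b_e\cdot e$ is the quantity used in~\cite{DDG,FT}.

\begin{lemma}\label{lemma:recenter}
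We have
\[
c\tau^2\leq F_e(\nu)-|\nu\cdot w|\leq C\tau^2,\qquad|b_e(\nu)|\leq C\tau,\qquad b_e(\nu)\cdot e\geq c\tau^2.
\]
If $V$ is closed, then $\delta_FV=\delta_{F_e}V$. In particular, $\delta_FV(gw)=\int b_e\cdot\nabla g\,dV$ for $g\in C^1_c$.
\end{lemma}

\begin{proof}
The first bounds follow from ellipticity and the identity
\[
F_e(\nu)-|\nu\cdot w|=\min_\pm\bigl(F(\nu)-\nu\cdot\nabla F(\pm e)\bigr).
\]
Since $\nabla F_e(\pm e)=\pm w$ and $F_e(\pm e)=a$, we have $b_e(\pm e)=0$, which gives the second. The body $W-p$ lies in the slab $\{|x\cdot e|\leq a\}$. Thus $|\nabla F_e(\nu)\cdot e|\leq a$ and $b_e\cdot e\geq a(F_e(\nu)-|\nu\cdot w|)$. Finally, $\delta_{F_e}V(X)-\delta_FV(X)=\partial V(X\otimes p-p\otimes X)$.
\end{proof}

Let $z$ be an affine function with gradient $e$. Taking $g=\varphi^2z$ and using Young's inequality, we obtain the Caccioppoli inequality
\begin{equation}\label{eqn:caccioppoli}
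\int\varphi^2\tau^2\,dV\leq C\int\bigl(z^2|\nabla\varphi|^2+\Lambda\varphi^2|z|\bigr)\,d\|V\|.
\end{equation}

\subsection{The constancy lemma}
We now rotate coordinates so that $e=e_N$. Along a sequence, $F$ is thus replaced by rotated copies $F_k$, which we may assume converge smoothly. All constants are uniform, and we suppress the index $k$ in $F$, $p$, $w$, and $a$.

Let $D_s:=B_s\cap e^\perp$, and let $\pi(x):=x-a^{-1}x_Nw$ be the projection onto $e^\perp$ along $w$. Its Jacobian on $\nu^\perp$ is $a^{-1}|\nu\cdot w|=1+O(\tau)$. Fix $s<1$. For $y\in D_s$, let $u^\pm(y)$ be the number of points of $V$ in $\pi^{-1}(y)\cap B_{(1+s)/2}$ with $\pm\nu\cdot w>0$, counted with multiplicity.

The varifolds below lie in thin slabs, by~\eqref{eqn:height}. Hence the counts for different values of $s$ agree for large $k$. Moreover, for $\psi\in C^1_c(D_s)$, the function $\psi\circ\pi$ is an admissible test function in $B_{(1+s)/2}$.

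\begin{lemma}\label{lemma:constancy}
Let $V_k$ be closed integral varifolds in $B_1$ with bounded masses and mean curvature bounded by $\Lambda_k\to0$, and suppose that $\int x_N^2\,d\|V_k\|\to0$. Along a subsequence, there are integers $Q_\pm\geq0$ such that
\[
V_k\rightharpoonup\cH^m\mres D_1\otimes(Q_+\delta_e+Q_-\delta_{-e}).
\]
For each $s<1$, we have $u_k^\pm\to Q_\pm$ in $L^1(D_s)$, and $u_k^+-u_k^-=Q_+-Q_-$ a.e.~on $D_s$ for large $k$.
\end{lemma}

\begin{proof}
By~\eqref{eqn:caccioppoli}, $\int\tau^2\,dV_k\to0$ locally. For $v\in e^\perp$, testing $\partial V_k=0$ with $g(w\otimes v-v\otimes w)$ gives
\begin{equation}\label{eqn:closed}
\int(\nu\cdot w)\,\partial_vg\,dV_k=\int(\nu\cdot v)\,\partial_wg\,dV_k.
\end{equation}
For $g=\psi\circ\pi$ the right-hand side vanishes. By the area formula, $u_k^+-u_k^-$ is a constant integer.

Next, we compute
\[
\delta_{F_e}V_k((\psi\circ\pi)v)=\int\bigl[F_e(\nu)v-(\nu\cdot v)\,\pi\nabla F_e(\nu)\bigr]\cdot(\nabla\psi)\circ\pi\,dV_k.
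\]
Both $\nu\cdot v$ and $\pi\nabla F_e(\nu)$ vanish at $\nu=\pm e$, so the bracket equals $|\nu\cdot w|v+O(\tau^2)$. Therefore $u_k:=u_k^++u_k^-$ satisfies $\nabla u_k=\Div X_k+Y_k$, for measures $X_k,Y_k$ that tend to zero locally in total variation.

Allard's strong constancy lemma~\cite{All86} now shows that $u_k$ is precompact in $L^1_{\rm loc}$. We recall the argument in the form of~\cite{DR}. After mollifying at sufficiently small scales, we may assume that everything is smooth. For a cutoff $\chi\geq0$, write $\nabla(\chi u_k)=\Div(\chi X_k)+Z_k$, where $Z_k$ is bounded in $L^1$ with fixed compact support. Then $\chi u_k=f_k+g_k$, where
\[
f_k:=\Delta^{-1}\dv\Div(\chi X_k),\qquad g_k:=\Delta^{-1}\dv Z_k.
\]
The functions $g_k$ are precompact in $L^1_{\rm loc}$. The functions $f_k$ tend to zero in distributions, and in measure by the weak $(1,1)$ estimate. Their negative parts are bounded by $|g_k|$, so they tend to zero in $L^1_{\rm loc}$. Hence $f_k\to0$ in $L^1_{\rm loc}$, which proves precompactness.

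Every limit of $u_k$ has zero gradient. Thus, along a subsequence, the integer-valued functions $u_k^\pm$ converge in $L^1_{\rm loc}$ to constants, which must be integers. The convergence of $V_k$ follows from the area formula, since $\int\tau^2\,dV_k\to0$ locally.
\end{proof}

\subsection{Excess decay}

\begin{proposition}\label{prop:decay}
There are constants $\vartheta\in(0,\frac18)$, $\eta_0>0$, and $C_1$ with the following property. Let $V$ be closed and integral in $B_r(x)$, with mean curvature bounded by $\Lambda$ and $x\in\spt\|V\|$. Suppose that, for a hyperplane $P$ with normal $e$ and some $\eta\in(0,\eta_0]$,
\[
\|V\|(B_r(x))\leq\tfrac32\omega_mr^m,\qquad\bE(x,r,P)+\Lambda r\leq\eta^2.
\]
Then $\|V\|(B_{\vartheta r}(x))\leq\frac32\omega_m(\vartheta r)^m$, and there is a hyperplane $P'$ with normal $e'$ such that
\[
|e'-e|\leq C_1\eta,\qquad\bE(x,\vartheta r,P')\leq\vartheta\eta^2.
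\]
\end{proposition}

\begin{proof}
Take $x=0$ and $r=1$. It suffices to prove the conclusion along a subsequence of any sequence $V_k$ with $\eta_k\to0$, with $\vartheta$ and $C_1$ depending only on $F$. After rotating, $P_k=\{z=0\}$, where $z=x_N-c_k$ and $c_k\to0$ by~\eqref{eqn:height}.

In Lemma~\ref{lemma:constancy}, the density bound and the mass hypothesis force $Q_++Q_-=1$. This gives the mass bound on $B_\vartheta$. Reversing $e$ if necessary, we may assume that $Q_+=1$. Together with~\eqref{eqn:caccioppoli}, this yields
\begin{equation}\label{eqn:tilt}
\int_{B_{3/4}}\tau^2\,dV_k\leq C\eta_k^2,\qquad V_k\bigl(B_{3/4}\times\{\nu\cdot e<0\}\bigr)\to0.
\end{equation}

\noindent\textbf{Step 1.} For $y\in D_{1/2}$, let $h_k(y)$ be the sum of the values of $z/\eta_k$ over the fiber of $y$ in $B_{3/4}$, counted with multiplicity and with the sign of $\nu\cdot w$. Then $\|h_k\|_{L^1}\leq C$. Let $\nu'$ be the orthogonal projection of $\nu$ onto $e^\perp$. Taking $g=z\,\psi\circ\pi$ in~\eqref{eqn:closed} gives
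\begin{equation}\label{eqn:gradient}
\int h_k\nabla\psi\,dy=\eta_k^{-1}\int(\psi\circ\pi)\,\nu'\,dV_k.
\end{equation}
By~\eqref{eqn:tilt}, the functions $h_k$ are bounded in $BV(D_{1/2})$, so they subconverge in $L^1$ to a function $h$. The Cauchy-Schwarz inequality in~\eqref{eqn:gradient} gives $\|\nabla h\|_{L^2}\leq C$.

\smallskip\noindent\textbf{Step 2.} By Lemma~\ref{lemma:recenter},
\[
\int\pi b_e(\nu)\cdot(\nabla\psi)\circ\pi\,dV_k=O(\Lambda_k)=o(\eta_k),
\]
and $\pi b_e(\nu)=-(\nu\cdot w)\,\pi\nabla F_e(\nu)$. This vector differs from $-aD^2F(e)\nu'$ by $O(\tau^2)$ when $\nu\cdot e\geq0$, and by $O(\tau)$ otherwise. By~\eqref{eqn:tilt} and Cauchy-Schwarz, the difference has integral $o(\eta_k)$. Using~\eqref{eqn:gradient}, we conclude that $\dv(D^2F(e)\nabla h)=0$ in $D_{1/2}$, where $F$ now denotes the limit integrand. Thus $h$ is smooth, and its affine Taylor polynomial $\ell$ at the origin satisfies
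\[
|\nabla\ell|\leq C,\qquad|h(y)-\ell(y)|\leq C|y|^2\quad\text{on }D_{1/4}.
\]

\noindent\textbf{Step 3.} We claim that
\begin{equation}\label{eqn:strong}
\int_{B_{1/4}}|z/\eta_k-h\circ\pi|^2\,d\|V_k\|\to0.
\end{equation}
Over $G_k:=\{u_k^+=1,\ u_k^-=0\}$, almost every fiber consists of one point, at which $z/\eta_k=h_k\circ\pi$. Since $u_k^\pm$ are integers converging to $Q_\pm$ in $L^1$, we have $\int_{D_{1/2}\setminus G_k}u_k\to0$. The part of $V_k$ on which the Jacobian of $\pi$ is below $\frac12$ has vanishing mass, by~\eqref{eqn:tilt}. The area formula thus shows that the integrand in~\eqref{eqn:strong} tends to zero in $\|V_k\|$-measure.

It remains to prove uniform integrability. Let $\varphi\in C^1_c(B_{3/4})$ equal one on $B_{1/4}$, and put $g_k:=\varphi^2z^2/\eta_k^2$. Since $|\nabla^Mz|\leq\tau$, we have $\int(g_k+|\nabla^Mg_k|)\,d\|V_k\|\leq C$. Applying~\eqref{eqn:functional} to smooth approximations of $(g_k-t)_+$ gives $\int(g_k-t)_+\,d\|V_k\|\leq Ct^{-1/m}$. As $h$ is bounded on $D_{1/3}$, this proves~\eqref{eqn:strong}.

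Finally, let $P_k':=\{z=\eta_k\,\ell\circ\pi\}$. Its normal is within $C\eta_k$ of $e$, and~\eqref{eqn:strong} gives
\[
\lim_{k\to\infty}\eta_k^{-2}\,\bE(0,\vartheta,P_k')=\vartheta^{-m-2}\int_{D_\vartheta}|h-\ell|^2\leq C\vartheta^2.
\]
We choose $\vartheta$ so that $C\vartheta\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allard}]
Let $x_0=0$, $r=1$, and $\Sigma:=\spt\|V\|\cap B_{3/4}$, and let $e$ be normal to $P$. For small $\ve$, Lemma~\ref{lemma:constancy} and a contradiction argument show that $|u^+-u^-|=1$ a.e.~on $D_{2/3}$, and that $\|V\|(B_{1/8}(x))\leq\frac32\omega_m8^{-m}$ for all $x\in\Sigma$.

We may therefore iterate Proposition~\ref{prop:decay} at each $x\in\Sigma$, with radii $r_j=\vartheta^j/8$. Each step multiplies $\eta^2$ by $2\vartheta\leq\vartheta^{1/2}$. We obtain hyperplanes $P_j$ with $\bE(x,r_j,P_j)\leq C\ve r_j^{1/2}$, whose normals converge to a vector $e(x)$ at the rate $C\ve^{1/2}r_j^{1/4}$. With $\beta:=\frac1{2m+4}$, the bound~\eqref{eqn:height} gives
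\[
|e(x)-e|\leq C\ve^{\frac12},\qquad|(y-x)\cdot e(x)|\leq C\ve^{\frac1{m+2}}|y-x|^{1+\beta}\qquad\text{for }x,y\in\Sigma.
\]
In particular, $\Sigma$ lies on a graph of small slope over $P$, and $\pi$ is bi-Lipschitz on $\Sigma$. The image $\pi(\Sigma)$ contains almost every point of $D_{2/3}$, and hence all of it, because the support is closed.

Thus $\Sigma\cap\pi^{-1}(D_{2/3})$ is a $C^{1,\beta}$ hypersurface containing $\Sigma\cap B_{1/2}$. The mass bounds at the radii $r_j$ force $\theta_++\theta_-=1$, and the orientation is constant because $u^+-u^-$ is. The graph function solves a quasilinear elliptic equation in divergence form with bounded right-hand side. It is therefore $C^{1,\alpha}$ for all $\alpha<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compactness}]
At each point of $\partial^*E$, the blow-up is a hyperplane of multiplicity one, so Theorem~\ref{thm:allard} applies at small scales. Corollary~\ref{cor:density} gives $\cH^m\mres\spt\|V\|\leq C\|V\|$. This proves $(i)$.

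For $(ii)$, let $V$ be a weak limit. It is closed, has mean curvature bounded by $\Lambda$, and inherits the density bound. Its support therefore has locally finite $\cH^m$-measure. By Proposition~\ref{prop:rank}, its augmented stress measure has rank at least $m$ almost everywhere.

By~\cite{ADHR}, a matrix-valued measure whose divergence is a measure has rank less than $m$ almost everywhere on each set of zero $m$-dimensional integral-geometric measure. Hence $\|V\|$ vanishes on such sets, and it is rectifiable by the Besicovitch-Federer theorem.

At $\|V\|$-a.e.~point, the blow-up of $V$ is then $\theta\cH^m\mres e^\perp\otimes\sigma$, where $\sigma$ is the distribution of normals at that point. Applying Lemma~\ref{lemma:constancy} to a diagonal sequence of rescalings gives $\theta\sigma=Q_+\delta_e+Q_-\delta_{-e}$ with integers $Q_\pm$. Thus $V$ is integral.
\end{proof}

\section{Critical points of the isoperimetric problem}

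We begin with a weak maximum principle. The proof is the barrier argument of~\cite{SW}, with the center of the Wulff shape now depending on the point.

\begin{lemma}\label{lemma:max}
Let $V$ be closed, with mean curvature bounded by $\Lambda$. Suppose that a smooth function $d$, restricted to $\spt\|V\|$, has a strict local maximum at $x_0$, and that $\nabla d(x_0)\neq0$. Then, with $e:=\nabla d/|\nabla d|$,
\[
\min_\pm\tr\bigl(D^2F(\pm e)D^2d\bigr)\leq C\Lambda|\nabla d|\qquad\text{at }x_0.
\]
\end{lemma}

\begin{proof}
Let $p,w,a,\tau$ be associated with the variable direction $e(x)$. Adding $\partial V(g(w\otimes p-p\otimes w))=0$ to the first variation gives
\begin{equation}\label{eqn:variable}
\delta_FV(gw)=\int\bigl(b_{e(x)}(\nu)\cdot\nabla g+g\,G(x,\nu)\bigr)\,dV,
\end{equation}
where $G:=B:Dw+\nu\cdot\Div(w\otimes p-p\otimes w)$ is smooth.

The identity~\eqref{eqn:variable} also holds for the level sets of $d$, with either orientation $\nu=\pm e$. On them $b_e=0$, and the first variation equals $\int\dv(\nabla F(\nu))\,gw\cdot\nu$. Hence
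\[
G(x,\pm e)=a\,|\nabla d|^{-1}\tr\bigl(D^2F(\pm e)D^2d\bigr).
\]
If the lemma fails with $C=\sup_e|w|/a$, then $G(x,\pm e)\geq\Lambda|w|+\delta$ near $x_0$, for some $\delta>0$.

Normalize $d(x_0)=0$ and take $g=(d+t)_+^2$ near $x_0$, with $t>0$ small. On $\spt\|V\|$, this function has compact support and $(d+t)_+\geq g/t$. By Lemma~\ref{lemma:recenter} and~\eqref{eqn:variable},
\[
0\geq\int g\,\bigl(c't^{-1}\tau^2-C'\tau+\delta\bigr)\,dV,
\]
where $c',C'>0$ do not depend on $t$. The bracket is positive for small $t$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alexandrov}]
We use the method of Montiel and Ros~\cite{MR}. As in~\cite{DM,DKS}, the main point is that almost no point of $E$ is nearest to the singular set.

Let $V$ be the boundary of $E$, and write $M:=\partial^*E$ and $\Sigma:=\spt\|V\|$. Criticality means that $\delta_FV(X)=H\int_MX\cdot\nu$ for a constant $H$. By Corollary~\ref{cor:density}, $\Sigma$ is compact. Testing with $X(x)=x$ shows that $H>0$ and that, with $R:=m/H$,
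\begin{equation}\label{eqn:minkowski}
|E|=\frac{R}{m+1}\int_MF(\nu)\,d\cH^m.
\end{equation}
By Corollary~\ref{cor:compactness} and elliptic regularity, $M$ is smooth and $\cH^m(\Sigma\setminus M)=0$. Up to a null set, $E$ equals a bounded open set $\Omega$ that is a union of components of $\bR^N\setminus\Sigma$. On $M$, set $\xi:=\nabla F(\nu)$. The eigenvalues $\kappa_1,\dots,\kappa_m$ of its tangential differential are real, and their sum is $H$.

\smallskip\noindent\textbf{Step 1.} Let $\gamma$ be the gauge of $W$. It is smooth away from the origin, and $\ker D^2\gamma(x)=\bR x$. The function
\[
\rho(y):=\min_{x\in\Sigma}\gamma(x-y)
\]
is locally semiconcave in $\Omega$, so it is twice differentiable at a.e.~$y\in\Omega$. At such a point the minimizer $x=x(y)$ is unique, and
\begin{equation}\label{eqn:foot}
\nabla\gamma(x-y)=-\nabla\rho(y),\qquad x=y+\rho(y)\nabla F(-\nabla\rho(y)).
\end{equation}
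We claim that $x(y)\in M$ for a.e.~$y\in\Omega$.

Write $q:=\nabla\gamma(x-y)$, $A:=D^2\gamma(x-y)$, and $A':=A-D^2\rho(y)$. For $x+h\in\Sigma$, expanding the inequality $\gamma(x+h-y-k)\geq\rho(y+k)$ gives
\[
q\cdot h+\tfrac12Ah\cdot h-Ah\cdot k+\tfrac12A'k\cdot k\geq-o(|h|^2+|k|^2).
\]
Suppose that $A'v=0$ and $Av\neq0$ for some $v$. Taking $k=L(Av\cdot h)v$ shows that, for every $L>0$, the function
\[
d(x+h):=-q\cdot h+L(Av\cdot h)^2-(|A|+1)|h|^2
\]
has a strict local maximum on $\Sigma$ at $x$. The vector $Av$ is orthogonal to $x-y$ and $q$ is not, so $Av$ is not parallel to $q$. For large $L$, this contradicts Lemma~\ref{lemma:max}.

Hence $\ker A'\subset\ker A$, and $A'$ has rank at least $m$. By~\eqref{eqn:foot}, the map $y\mapsto x(y)$ is approximately differentiable a.e., with $A\,Dx=A'$. So $Dx$ is injective on one of the coordinate hyperplanes. We split almost all of $\Omega$ into countably many pieces on which $x(\cdot)$ is Lipschitz and this hyperplane is fixed. The area formula on its translates and Fubini's theorem show that the preimage of the $\cH^m$-null set $\Sigma\setminus M$ is null. This proves the claim.

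\smallskip\noindent\textbf{Step 2.} For $x\in M$, let $T(x)$ be the supremum of those $t\geq0$ for which $x-t\xi(x)+tW$ has its interior in $\Omega$. These bodies increase with $t$ and are tangent to $M$ at $x$. Comparing curvatures gives $T\kappa_i\leq1$ for all $i$, and hence $T\leq R$.

By Step 1, almost every $y\in\Omega$ equals $x-t\xi(x)$ with $x\in M$ and $t=\rho(y)\leq T(x)$. The area formula and the inequality of arithmetic and geometric means give
\[
|E|\leq\int_MF(\nu)\int_0^{T}\prod_{i=1}^m(1-t\kappa_i)\,dt\,d\cH^m\leq\int_MF(\nu)\int_0^{T}\Bigl(1-\frac tR\Bigr)^m dt\,d\cH^m.
\]
By~\eqref{eqn:minkowski}, we must have $T=R$ almost everywhere, and so $\kappa_i=1/R$ on $M$ for all $i$. Thus $x-R\xi(x)$ is locally constant on $M$. Its values form a countable set $\Gamma$, and the interior of $z+RW$ lies in $\Omega$ for each $z\in\Gamma$.

\smallskip\noindent\textbf{Step 3.} The triangle inequality gives $\rho(y)\geq R-\gamma(y-z)$ for all $z\in\Gamma$. By Step 2, for almost every $y\in\Omega$ equality holds for some $z\in\Gamma$, and $\rho(y)<R$. By continuity,
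\[
\rho=\sup_{z\in\Gamma}\bigl(R-\gamma(\cdot-z)\bigr)\qquad\text{on }\Omega.
\]
The open set $\Omega':=\Omega\setminus\overline\Gamma=\Omega\cap\{\rho<R\}$ therefore has full measure in $\Omega$. On it, $\rho$ is locally both semiconvex and semiconcave, hence locally $C^{1,1}$.

The map $y\mapsto y-(R-\rho)\nabla F(-\nabla\rho)$ is locally Lipschitz on $\Omega'$ and takes values in the countable set $\Gamma$ almost everywhere. Its differential vanishes a.e., so it equals a constant $z$ on each component $U$ of $\Omega'$. Thus $\rho=R-\gamma(\cdot-z)$ on $U$. Since $\rho\in\{0,R\}$ on $\partial U$, the set $U$ is open and closed in the connected set $\{0<\gamma(\cdot-z)<R\}$, so the two coincide. The components are disjoint and have equal volume, so there are finitely many of them.
\end{proof}

\end{document}
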